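# The complete graph minimises the cover time of large reversible Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous and Fill asked for a proof that every reversible Markov chain on $n$ states, started from stationarity, has mean cover time at least $(n-1)H_{n-1}$, the value for the complete graph. We prove this exact inequality for all sufficiently large $n$ and show that the complete graph is the only minimiser. The proof compares the chain with an independent poissonised occupancy scheme through an exact identity. The same identity gives, for every $n$, a Sudakov–Fernique inequality and a Rayleigh monotonicity principle for cover times.

## 1. Introduction

Let $P$ be an irreducible reversible transition matrix on a set $V$ of $n$ states, with stationary law $\pi$. Let $T_v\ge0$ be the time of the first visit to $v$. Put $\tau(S)=\max_{v\in S}T_v$, so that $\tau=\tau(V)$ is the cover time, and write $H_n=\sum_{i\le n}1/i$.

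Random walk on the complete graph $K_n$ is a coupon collector, with mean cover time $(n-1)H_{n-1}$. In their 1994 chapter on cover times, Aldous and Fill [2, §6.6] pose the open problem of proving that
$$\mathbb E_\pi\tau\ge (n-1)H_{n-1}$$
for every reversible chain on $n$ states.

### Previous results

- Matthews' bound [10] gives the inequality when all mean hitting times between distinct states are at least $n-1$.
- Aldous [1] proved $\mathbb E_\pi\tau\ge cn\log n$ for simple random walk on any graph, deducing it from a result on stationary reversible chains.
- Feige [6] proved the lower bound $(1-o(1))n\log n$ for simple random walk on any unweighted graph, from any starting vertex.
- Ding, Lee and Peres [4] determined the cover time of every weighted graph up to a constant factor. Zhai [12] obtained first-order asymptotics when hitting times are negligible compared with the cover time.
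- Dubroff and Kahn [5] proved that covering a simple graph in linear time is exponentially unlikely.

To my knowledge, Feige's is the best previous universal lower bound on the mean. Even for unweighted graphs it does not determine the term of order $n$.

### New results

**Theorem 1.** *There is an absolute constant $n_0$ such that every irreducible reversible chain on $n\ge n_0$ states satisfies*
$$\mathbb E_\pi\tau\ge (n-1)H_{n-1}.$$
*Equality holds only for simple random walk on $K_n$.*

In particular, for $n\ge n_0$ the complete graph is the unique connected $n$-vertex graph minimising the usual cover time $\max_v\mathbb E_v\tau$.

The constant $n_0$ is effective but very large. I do not settle the values $n<n_0$.

Both reversibility and the stationary start matter. A directed cycle is covered in $n-1$ steps. A path with rapidly increasing edge weights, started at its light end, is covered in about $n$ steps.

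The second result has no restriction on the number of states. Write $h(u,v)=\mathbb E_uT_v$, and let $R(u,v)=h(u,v)+h(v,u)$ be the commute time.

**Theorem 2.** *Take two finite irreducible reversible chains whose state spaces contain a nonempty set $S$, and use primes for the second chain. Suppose that $R'(u,v)\le\lambda R(u,v)$ for all $u,v\in S$.*

*(a) For $o\in S$, the mean time to start at $o$, visit all of $S$ and return to $o$ is at most $\lambda$ times as large for the second chain as for the first.*

*(b) If also $\mathbb E'_{\pi'}T_v\le\lambda\,\mathbb E_\pi T_v$ for all $v\in S$, then $\mathbb E'_{\pi'}\tau(S)\le\lambda\,\mathbb E_\pi\tau(S)$.*

On a weighted graph, commute time is twice the total edge weight times effective resistance [2, Ch. 3]. So (a) shows that *the mean cover-and-return time, divided by the total edge weight, is nonincreasing in every edge weight*. By contrast, the unnormalised cover time can move in either direction when an edge is added; see [11].

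### Method

Gnedin, Janson and Malinovsky [7] study an occupancy scheme stopped when a prescribed number of boxes remain underfilled. They poissonise to make the boxes independent, and describe the stopped maximum through an extremal process independent of the stopping time. Our construction resembles this device.

For a Markov chain, poissonisation does not make the states independent. We therefore run an independent poissonised occupancy scheme beside the chain, with one box for each target state. For every $j$, we stop the chain when $j$ targets remain unvisited and take the maximum of the filling times of those $j$ boxes.

These stopped maxima form a staircase. Matthews' conditioning argument [10] applies to it in both directions and gives an exact formula for the difference of the two mean cover times (§3). We then choose the rates of the boxes (§4), control the atypical states deterministically (§5), and show that the remaining error is negligible relative to the gain (§§6–7).

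## 2. Poissonisation

Put $Q=(1-\frac1n)P+\frac1nI$ and run $Q$ at the jumps of a rate-one Poisson process. This chain makes $P$-steps at rate $1-1/n$, so its mean cover time is $n/(n-1)$ times that of $P$.

Except in the proof of Theorem 2, all notation now refers to this chain, started from $\pi$. Theorem 1 becomes
$$\mathbb E\tau+1\ge nH_n,\quad\text{with equality only if } Q(u,v)\equiv 1/n. \tag{1}$$

Let $\Pi(u,v)=\pi_v$ and $D=Q-\Pi$. The operator $D$ is self-adjoint on $L^2(\pi)$, kills constants, and has spectrum in $(-1,1)$. For a function $f(\theta)$ define the symmetric kernel
$$[f](u,v)=f(D)(u,v)/\pi_v.$$
It is positive semidefinite when $f\ge0$ on the spectrum. Set
$$G=\Big[\frac1{1-\theta}\Big],\qquad K=\Big[\theta+\frac{\theta^2}4\Big],\qquad B=\Big[\frac{\theta^2}{1-\theta}-\frac{\theta^2}4\Big],$$
$$g_v=G(v,v),\qquad q_v=[\theta^2](v,v),\qquad x_v=n\pi_v .$$

The identity $(I-Q)(I-D)^{-1}=I-\Pi$ gives the standard formulas
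$$h(u,v)=g_v-G(u,v),\qquad \sum_u\pi_uG(u,v)=1,\qquad \mathbb E_\pi T_v=g_v-1. \tag{2}$$
These hold for any irreducible reversible transition matrix, in discrete or rate-one continuous time. By definition,
$$G(u,v)=\mathbf 1_{\{u=v\}}/\pi_v+K(u,v)+B(u,v). \tag{3}$$

On $(-1,1)$ we have $\theta^2/(1-\theta)\ge\theta^2/2$ and $(\theta+\theta^2/4)^2\le2\theta^2$. Hence $B$ is positive semidefinite, and
$$q_v\le4B(v,v),\qquad \sum_u\pi_uK(u,v)^2\le2q_v. \tag{4}$$

Finally, let $\widetilde Q=Q+Q^2/4$, a nonnegative matrix with row sums $5/4$. Since $D^2=Q^2-\Pi$ and $Q(v,v)\ge1/n$,
$$K(u,v)\le\frac{\widetilde Q(v,u)}{\pi_u},\qquad K(v,v)\ge\frac1{x_v}-1+\frac{q_v}4. \tag{5}$$

## 3. The staircase identity

Let $S\subseteq V$ be nonempty. Let $(\zeta_v)_{v\in S}$ be almost surely distinct random numbers, independent of the chain.

The *staircase* consists of those $v\in S$ for which no $w\in S$ has both $T_w>T_v$ and $\zeta_w>\zeta_v$. List it as $p_1,\dots,p_\ell$ in increasing order of $T$, which is decreasing order of $\zeta$. Thus $p_1$ maximises $\zeta$, and $p_\ell$ is the last state of $S$ to be visited.

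**Lemma 3.** *We have*
$$\mathbb E_\pi\tau(S)+1=\frac12\,\mathbb E\Big[g_{p_1}+\sum_{i<\ell}R(p_i,p_{i+1})+g_{p_\ell}\Big]. \tag{6}$$
*If the $\zeta_v$ are independent exponentials with means $a_v$, then*
$$\begin{aligned}
\mathbb E_\pi\tau(S)+1-\mathbb E\max_S\zeta=\frac12\,\mathbb E\Big[&(g_{p_1}-a_{p_1})+(g_{p_\ell}-a_{p_\ell})\\
&+\sum_{i<\ell}\big(R(p_i,p_{i+1})-a_{p_i}-a_{p_{i+1}}\big)\Big].
\end{aligned} \tag{7}$$

*Proof.* Condition on $\zeta$ and list $S$ as $v_1,v_2,\dots$ in decreasing order of $\zeta$. Put $\tau_j=\max_{i\le j}T_{v_i}$.

For $j\ge2$, the state $v_j$ is on the staircase exactly when $T_{v_j}>\tau_{j-1}$. This event is determined at the stopping time $\tau_{j-1}$, when the chain is at the most recent staircase point. Applying the strong Markov property to each increment $\tau_j-\tau_{j-1}$ gives, for any initial law $\mu$,
$$\mathbb E_\mu\tau(S)=\mathbb E\Big[\sum_u\mu_uh(u,p_1)+\sum_{i<\ell}h(p_i,p_{i+1})\Big]. \tag{8}$$
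By (2), $h(u,v)=\frac12(R(u,v)+g_v-g_u)$, which is a form of the cyclic tour identity of [3]. Taking $\mu=\pi$ and telescoping gives (6).

Now condition on the chain instead, and reveal the $\zeta_v$ in decreasing order of $T_v$. The records are exactly the staircase points. By lack of memory, a record at $v$ raises the running maximum by $a_v$ on average. Hence $\mathbb E\max_S\zeta=\mathbb E\sum_i a_{p_i}$. Subtracting this from (6) gives (7). ∎

**Proof of Theorem 2.** Run the two chains independently, and use the hitting times of each as the $\zeta$ of the other. The two staircases are the same sequence read in opposite directions.

For (b), rewrite (6) as
$$\mathbb E_\pi\tau(S)=\frac12\,\mathbb E\Big[(g_{p_1}-1)+\sum_{i<\ell}R(p_i,p_{i+1})+(g_{p_\ell}-1)\Big].$$
The bracket is invariant under reversal and $g_v-1=\mathbb E_\pi T_v$. The two chains can therefore be compared term by term.

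For (a), we may assume $S\ne\{o\}$. Start both chains at $o$ and use the staircase of $S\setminus\{o\}$. Adding the return time to (8) and telescoping shows that the mean cover-and-return time is
$$\frac12\,\mathbb E\Big[R(o,p_1)+\sum_{i<\ell}R(p_i,p_{i+1})+R(p_\ell,o)\Big].$$
Again compare term by term. ∎

## 4. Choosing the independent scheme

**Constants.** Fix $\alpha=1/100$. Let $\varepsilon>0$ be a sufficiently small absolute constant, put $\eta=\varepsilon^4$, and let $n$ be sufficiently large in terms of $\varepsilon$. The letters $c,C$ denote positive absolute constants that do not depend on $\varepsilon$. Constants $C_\varepsilon$ may depend on $\varepsilon$.

### 4.1 The target set

Put $b_v=1/\pi_v+K(v,v)$. By (5),
$$b_v\ge\frac{n+1}{x_v}-1+\frac{q_v}4. \tag{9}$$
Call $v$ *heavy* if $x_v>1+\eta$. Call a non-heavy state *hard* if $b_v>(1+2\eta)n$, and *regular* otherwise. By (9), regular states satisfy
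$$1-2\eta\le x_v\le1+\eta,\qquad (1-\eta)n\le b_v\le(1+2\eta)n,\qquad q_v\le12\eta n. \tag{10}$$

Discard the heavy states. Then repeat the following step while some hard state is neither selected nor deleted.

> Select such a state $v$ with least $\pi_v$. Delete every remaining unselected state $u$ with $\widetilde Q(v,u)>\eta/40$.

Each step deletes at most $50/\eta$ states. Let $M$ be the set of selected states, let $W$ be the set of undeleted regular states, and put $S=M\cup W$. The number $L$ of non-heavy states outside $W$ satisfies $L\le51|M|/\eta$.

Define $a_v$ and $\chi_v\ge0$ by
$$a_v=\begin{cases}b_v,&v\in W,\\(1+\eta)n,&v\in M,\end{cases}\qquad\qquad \chi_v^2=B(v,v)+\frac{\eta n}4\mathbf 1_{\{v\in M\}}.$$
From now on the $\zeta_v$ are independent exponentials with means $a_v$. They are the first arrival times in a poissonised occupancy scheme.

Since $\pi_u\ge1/(2n)$ on $W$, (4) and (10) give
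$$\sum_{u\in W}K(u,v)^2\le4nq_v\le\min\{48\eta n^2,\ 16n\chi_v^2\}\qquad(v\in W). \tag{11}$$

**Lemma 4.** *For $v\in S$ we have $g_v-a_v\ge\chi_v^2$. For distinct $u,v\in S$,*
$$R(u,v)-a_u-a_v\ge(\chi_u-\chi_v)^2-2K(u,v)\mathbf 1_{\{u,v\in W\}}.$$

*Proof.* For $v\in M$ we have $b_v-a_v\ge\eta b_v/2\ge\eta n/2$. Since $g_v=b_v+B(v,v)$, the first claim follows.

Let $B'$ be $B$ with $\eta n/4$ added to the diagonal entries indexed by $M$. On $S$ it is the Gram matrix of vectors of lengths $\chi_v$. Therefore
$$d(u,v):=B'(u,u)+B'(v,v)-2B'(u,v)\ge(\chi_u-\chi_v)^2.$$
If $u,v\in W$, then (3) gives $R(u,v)-a_u-a_v=d(u,v)-2K(u,v)$, as required.

Otherwise, name the states so that $v\in M$ and $u$ either lies in $W$ or was selected after $v$. Then $\pi_u\ge\pi_v/2$ and $\widetilde Q(v,u)\le\eta/40$. Also $b_v\ge1/\pi_v-1\ge1/(2\pi_v)$. So (5) gives $K(u,v)\le\eta b_v/10$, whence
$$b_v-a_v-2K(u,v)\ge\eta n/4.$$
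Together with $b_u-a_u\ge\frac{\eta n}4\mathbf 1_{\{u\in M\}}$, this yields $R(u,v)-a_u-a_v\ge d(u,v)$. ∎

Suppose $|M|\ge n^{1-\eta/2}$. Apply (7) with target set $M$. By Lemma 4 its right side is nonnegative, so
$$\mathbb E\tau+1\ge(1+\eta)nH_{|M|}\ge(1+\eta)(1-\eta/2)\,n\log n>nH_n.$$
Thus (1) holds strictly in this case. **Assume from now on that $|M|<n^{1-\eta/2}$.** In particular, $L=o(n)$.

### 4.2 The mean of the independent maximum

Define
$$J_1=\sum_{v\text{ heavy}}(x_v-1),\qquad J_2=\sum_{v\in W}\frac{(1-x_v)^2}{x_v},\qquad J=J_1+J_2+|M|.$$
Since $\sum_v x_v=n$, (10) gives $J_1\le2\eta|W|+L$. There are at most $J_1/\eta$ heavy states. Hence $n\le3|W|+2L/\eta$, and
$$|W|\ge n/4,\qquad n-|W|\le J_1/\eta+L. \tag{12}$$

Let $\nu_v=\mathbb P(\zeta_v=\max_S\zeta)$, a probability measure on $S$.

**Lemma 5.** $\ \mathbb E\max_S\zeta\ge nH_n+J+\frac12n\,\nu(M)$.

*Proof.* Put $m=|W|$ and let $\bar a$ be the average of $a_v$ over $W$. We have
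$$\frac1x-1=(1-x)+\frac{(1-x)^2}x,\qquad \sum_{v\in W}(1-x_v)=\sum_{v\notin W}(x_v-1)\ge J_1-L.$$
By (9), and since $1\le(n+1)/m\le5$,
$$\bar a\ge n+J_1+J_2-5L.$$
By (12),
$$nH_m\ge nH_n-4(n-m)\ge nH_n-4J_1/\eta-4L.$$

The expected maximum of independent exponentials is a convex, symmetric, increasing function of their means. It therefore does not increase if the means on $W$ are all replaced by $\bar a$, or by a smaller positive number.

Whatever the means on $W$, lack of memory gives
$$\mathbb E\max_S\zeta\ge\mathbb E\max_W\zeta+n\,\mathbb P\big(\max_M\zeta>\max_W\zeta\big), \tag{13}$$
where the maximum over an empty set is $0$. Using (13) with the original means, and then averaging the means on $W$, gives
$$\mathbb E\max_S\zeta\ge nH_n+(J_1+J_2)H_m-4J_1/\eta-9LH_n+n\nu(M). \tag{14}$$

Alternatively, first replace all the means on $W$ by $n-5L$. Then
$$\mathbb P\big(\max_W\zeta\le n\log n\big)\ge(1-1/n)^n\ge\tfrac14,$$
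$$\mathbb P\big(\max_M\zeta>n\log n\big)\ge\tfrac12\min\{1,|M|n^{-1/(1+\eta)}\}\ge\tfrac12|M|n^{-1+\eta/2}.$$
Now (13) gives
$$\mathbb E\max_S\zeta\ge nH_n-4J_1/\eta-9LH_n+\tfrac18|M|n^{\eta/2}. \tag{15}$$
Average (14) and (15). Since $L\le51|M|/\eta$ and $m\ge n/4$, the lemma follows for large $n$. ∎

## 5. Estimates valid for every order of visits

List $S$ as $y_1,y_2,\dots$ in *decreasing* order of hitting time. Then $U_j=\{y_1,\dots,y_j\}$ is the set of the last $j$ targets to be visited.

For $i<j$, the states $y_i,y_j$ are consecutive on the staircase exactly when $\zeta_{y_j}$ is the largest and $\zeta_{y_i}$ the second largest value on $U_j$. Let $\omega_{ij}=\omega_{ji}$ be the probability of this event given the chain. Define
$$\Gamma=\sum_{v\in S}\nu_v\chi_v^2+\sum_{i<j}\omega_{ij}(\chi_{y_i}-\chi_{y_j})^2+\chi_{y_1}^2,\qquad 
\Lambda=\sum_{\substack{i<j\\ y_i,y_j\in W}}\omega_{ij}K(y_i,y_j).$$
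Lemmas 3, 4 and 5 give
$$\boxed{\ \mathbb E\tau+1-nH_n\ \ge\ J+\tfrac12n\nu(M)+\tfrac12\mathbb E\Gamma-\mathbb E\Lambda.\ } \tag{16}$$
Only the last term can be negative, and the rest of the proof bounds it.

Put $\rho_v=n/a_v$, so that $\rho_v\in[1-2\eta,1+2\eta]$.

**Lemma 6.** *We have $\nu_v\le Cn^{-1+\alpha}$. For $i<j$,*
$$cj^{-2-\alpha}\le\omega_{ij}\le Cj^{-2+\alpha},$$
$$\Big|\omega_{ij}-\frac1{j(j-1)}\Big|\le Cj^{-2+\alpha}\Big(|\rho_{y_i}-1|+|\rho_{y_j}-1|+\frac1j\sum_{w\in U_j}|\rho_w-1|\Big).$$

*Proof.* With $u=y_i$ and $v=y_j$,
$$\omega_{ij}=\int_0^\infty\rho_ue^{-(\rho_u+\rho_v)t}\prod_{w\in U_j\setminus\{u,v\}}(1-e^{-\rho_wt})\,dt.$$
Uniformly for $s\in[\frac12,4]$, $\rho\in[\frac12,2]$ and integers $l\ge0$,
$$\int_0^\infty e^{-st}(1-e^{-\rho t})^l\,dt=\rho^{-1}\mathrm{Beta}(s/\rho,l+1)\asymp(l+1)^{-s/\rho}.$$
Bounding each rate by $1\pm2\eta$ gives the two-sided estimate on $\omega_{ij}$ for small $\eta$. The same argument bounds
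$$\nu_v=\int_0^\infty\rho_ve^{-\rho_vt}\prod_{w\in S\setminus\{v\}}(1-e^{-\rho_wt})\,dt,$$
since $|S|\ge n/4$.

Now regard the integral for $\omega_{ij}$ as a function on $[1-2\eta,1+2\eta]^{U_j}$, and use $1+t\le Ce^{\alpha t/2}$. The partial derivatives in $\rho_u$ and $\rho_v$ have absolute value at most $Cj^{-2+\alpha}$. Differentiating in another $\rho_w$ replaces the factor $1-e^{-\rho_wt}$ by $te^{-\rho_wt}$, which gives at most $Cj^{-3+\alpha}$. When all rates are $1$, the value is $1/(j(j-1))$ by symmetry. The mean value theorem finishes the proof. ∎

The next lemma is a Hardy-type inequality.

**Lemma 7.** *For every $j\le|S|$, $\ \sum_{v\in U_j}\chi_v^2\le Cj^{1+\alpha}\Gamma$.*

*Proof.* Let $m_j$ and $\sigma_j^2$ be the mean and variance of $\chi$ under the uniform law on $U_j$. The lower bound in Lemma 6 gives
$$\sigma_j^2=j^{-2}\sum_{i<l\le j}(\chi_{y_i}-\chi_{y_l})^2\le Cj^\alpha\Gamma.$$
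By Cauchy–Schwarz, $|m_j-m_{\lceil j/2\rceil}|\le\sqrt2\,\sigma_j$. Also $m_1^2\le\Gamma$. Iterating down to $1$ and summing a geometric series gives $m_j\le Cj^{\alpha/2}\sqrt\Gamma$. The sum in the lemma equals $j(m_j^2+\sigma_j^2)$. ∎

For $y_l\in W$, Cauchy–Schwarz, Lemma 6 and (11) give
$$\sum_{i\ne l,\ y_i\in W}\omega_{il}|K(y_i,y_l)|\le C\sqrt\eta\,n\Big(\sum_{i\ge1}\max(i,l)^{-4+2\alpha}\Big)^{1/2}\le C\varepsilon^2n\,l^{-3/2+\alpha}. \tag{17}$$
Summing over $l$ shows that $|\Lambda|\le C\varepsilon^2n$.

Define the set of *good* states by
$$Z=\{v\in W:\chi_v^2\le\varepsilon n\},\qquad N=|Z|.$$

Suppose $N<n^{1-2\alpha}$. Then $\nu(Z)\le Cn^{-\alpha}\le\frac12$, so
$$\tfrac12n\nu(M)+\tfrac12\Gamma\ge\tfrac12\varepsilon n\,\nu(S\setminus Z)\ge\tfrac14\varepsilon n.$$
For small $\varepsilon$ this exceeds the bound $C\varepsilon^2n$ on $|\Lambda|$, so (16) gives (1) strictly. **Assume from now on that $N\ge n^{1-2\alpha}$.**

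Let $\Lambda_Z$ be the part of $\Lambda$ coming from pairs inside $Z$. Every other pair in $\Lambda$ contains a state $y_l$ with $\chi_{y_l}^2>\varepsilon n$. Apply (17), and then Lemma 7 on dyadic blocks:
$$|\Lambda-\Lambda_Z|\le C\varepsilon\sum_l l^{-3/2+\alpha}\chi_{y_l}^2\le C\varepsilon\Gamma\sum_{k\ge0}2^{k(-1/2+2\alpha)}\le\frac\Gamma4.$$
Put $\Delta=J+\mathbb E\Gamma$. Then (16) yields
$$\mathbb E\tau+1-nH_n\ge\tfrac14\Delta-\mathbb E\Lambda_Z. \tag{18}$$

It remains to show that $\mathbb E\Lambda_Z\le\Delta/8$. Since $\Delta$ can be arbitrarily small, all further error bounds must be proportional to it.

## 6. The order in which good states are visited

For $v\in Z$ put
$$\delta_v=|1-x_v|+\frac{\chi_v}{\sqrt n}\le2\sqrt\varepsilon,\qquad\qquad \bar\delta=\Big(\frac1N\sum_{v\in Z}\delta_v^2\Big)^{1/2}.$$
For $u,v\in Z$ we have $|K(u,v)|\le4\sqrt n\,\chi_v$ by (11), and $|B(u,v)|\le\chi_u\chi_v\le\sqrt n\,\chi_v$. Hence
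$$|G(u,v)-n\mathbf 1_{\{u=v\}}|\le5n\delta_v,\qquad|\rho_v-1|\le C\delta_v\qquad(u,v\in Z). \tag{19}$$

For a set $A$, write $T_A=\min_{v\in A}T_v$.

**Lemma 8.** *Let $A\subseteq Z$ be nonempty. Start the chain from $\pi$ or from a state $y\in Z\setminus A$, and let $\mu$ be the law of its position at time $T_A$. Then for every $w\in A$,*
$$\Big|\mu(w)-\frac1{|A|}\Big|\le20\max_{v\in A}\delta_v.$$

*Proof.* For $w\in A$, the strong Markov property gives $h(y,w)=\mathbb E_yT_A+\sum_u\mu(u)h(u,w)$. By (2), this says
$$\sum_{u\in A}\mu(u)G(u,w)=\mathbb E_yT_A+G(y,w).$$
For the stationary start, the right side is $\mathbb E_\pi T_A+1$ instead. In either case (19) gives $|\mu(w)-\beta|\le10\delta_w$, for a number $\beta$ independent of $w$. Averaging over $w$ gives $|\beta-1/|A||\le10\max_A\delta$. ∎

Rank the states of $Z$ backwards, so that the last one visited has rank $1$. For $A\subseteq Z$, let $r(A)$ be the largest rank in $A$. Put
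$$\kappa=\frac{2(H_N-1)}{N(N-1)}.$$

**Lemma 9.** *If $A\subseteq Z$ and $t=|A|\in\{2,3\}$, then for $1\le s\le N$,*
$$\mathbb P(r(A)\le s)\le C(s/N)^{t-\alpha},\qquad\mathbb E\,r(A)^{-t}\le CN^{-t+\alpha}. \tag{20}$$
*If $A=\{u,v\}$ and $r=r(A)$, then*
$$\Big|\mathbb E\frac1{r(r-1)}-\kappa\Big|\le CN^{-2+\alpha}(\log N)(\delta_u+\delta_v+\bar\delta). \tag{21}$$

*Proof.* **A recursion.** Let $N'=N-t$, and list $Z\setminus A$ as $z_1,\dots,z_{N'}$ in decreasing order of hitting time. For $0\le m\le N'$ put
$$E_m=\{r(A)\le m+t\},\qquad f_m=\mathbb P(E_m),\qquad F_m=f_0+\dots+f_{m-1}.$$
Then $f_{N'}=1$, and $E_m=\{T_{z_{m+1}}<T_A\}$ for $m<N'$. Consequently
$$F_m=\mathbb E\,\#\{i\le m:T_{z_i}<T_A\}.$$

For $1\le m<N'$, this count vanishes off $E_m$. At the stopping time $T_{z_{m+1}}$, both the event $E_m$ and the unordered set $\{z_1,\dots,z_m\}$ are known. On $E_m$, apply the strong Markov property and Lemma 8 to $A\cup\{w\}$, for each $w$ in this set. For $m=N'$, apply Lemma 8 with the stationary start. For all $1\le m\le N'$ we obtain
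$$\frac{F_m}m=\frac{f_m}{t+1}+e_m,\qquad 
|e_m|\le20\,\mathbb E\Big[\mathbf 1_{E_m}\frac1m\sum_{i\le m}\max_{w\in A\cup\{z_i\}}\delta_w\Big]. \tag{22}$$

**Proof of (20).** By (22), $|e_m|\le40\sqrt\varepsilon f_m$. For small $\varepsilon$ it follows that
$$(t+1-\alpha)\frac{F_m}m\le f_m\le\frac{5F_m}m.$$
Hence $F_{m+1}\ge\big(1+\frac{t+1-\alpha}m\big)F_m$ for $1\le m<N'$. Multiplying these inequalities and using $F_{N'}\le N$ gives
$$F_m\le CN(m/N)^{t+1-\alpha},\qquad f_m\le C(m/N)^{t-\alpha}\qquad(m\ge1).$$
Since $f_0\le f_1$, this proves the first bound in (20). The second follows by summing over dyadic ranges of $r(A)$.

**Proof of (21).** Let $t=2$. On $E_m$, each $w\in\{z_1,\dots,z_m\}$ satisfies $r(A\cup\{w\})\le m+2$. So (22) and (20) give
$$|e_m|\le20(\delta_u+\delta_v)f_m+\frac{20}m\sum_{w\in Z\setminus A}\delta_w\,\mathbb P\big(r(A\cup\{w\})\le m+2\big)\le Cm^{2-\alpha}\xi,$$
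where $\xi=N^{-2+\alpha}(\delta_u+\delta_v+\bar\delta)$.

Put $\varphi_m=F_m/(m(m+1)(m+2))$. Then (22) gives
$$\varphi_{m+1}=\varphi_m-\frac{3e_m}{(m+1)(m+2)(m+3)},\qquad\varphi_{N'}=\frac{1/3+e_{N'}}{N(N-1)}.$$
Since $\sum_m m^{-1-\alpha}<\infty$,
$$\Big|\varphi_m-\frac1{3N(N-1)}\Big|\le C\xi\qquad(1\le m\le N'). \tag{23}$$
Two summations by parts give
$$\begin{aligned}
\mathbb E\frac1{r(r-1)}&=\frac1{N(N-1)}+\sum_{m=0}^{N'-1}\frac{2f_m}{(m+1)(m+2)(m+3)}\\
&=\frac1{N(N-1)}+2\varphi_{N'}+\sum_{m=1}^{N'-1}\frac{6\varphi_m}{m+3}.
\end{aligned}$$
Replacing every $\varphi_m$ by $1/(3N(N-1))$ turns the last line into $\kappa$. By (23), the error is at most $C\xi\log N$. ∎

## 7. Proof of Theorem 1

Lemma 7 with $j=|S|$ gives
$$\sum_{v\in S}\chi_v^2\le Cn^{1+\alpha}\Delta. \tag{24}$$
Put $\bar K=\big(N^{-2}\sum_{u,v\in Z}K(u,v)^2\big)^{1/2}$. From (11), (24) and $N\ge n^{1-2\alpha}$,
$$\bar K^2\le Cn^{5\alpha}\Delta,\qquad\bar\delta^{\,2}\le Cn^{-1+3\alpha}\Delta. \tag{25}$$

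For a pair $A=\{u,v\}\subseteq Z$, write $K_A=K(u,v)$ and $r=r(A)$. Let $i<j$ be the indices with $A=\{y_i,y_j\}$, and put $\omega_A=\omega_{ij}$. Then
$$\Lambda_Z=\sum_A\omega_AK_A,\qquad |U_j\cap Z|=r,$$
where sums over $A$ run over the unordered pairs in $Z$. Since $2\le r\le j$,
$$0\le\frac1{r(r-1)}-\frac1{j(j-1)}\le\frac C{r^2}\cdot\frac{j-r}j.$$
Combine this with Lemma 6, using (19) for $w\in Z$ and $|\rho_w-1|\le1$ for $w\in S\setminus Z$:
$$\Big|\omega_A-\frac1{r(r-1)}\Big|\le\frac{Cn^\alpha}{r^2}\Big(\delta_u+\delta_v+\frac1r\sum_{w\in(U_j\cap Z)\setminus A}\delta_w+\frac{j-r}j\Big).$$
Each $w$ in this sum has $r(A\cup\{w\})=r$. Taking expectations and applying Lemma 9, we get
$$\mathbb E\Lambda_Z\le I_1+I_2+I_3,$$
where
$$I_1=\kappa\sum_AK_A,\qquad I_2=\frac{Cn^{2\alpha}\log n}{N^2}\sum_A|K_A|(\delta_u+\delta_v+\bar\delta),$$
$$I_3=Cn^\alpha\,\mathbb E\sum_A\frac{|K_A|}{r^2}\cdot\frac{j-r}j.$$

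**The term $I_1$.** By (12), (24) and the definition of $Z$,
$$|V\setminus Z|\le\frac{J_1}\eta+L+\frac1{\varepsilon n}\sum_{v\in S}\chi_v^2\le C_\varepsilon n^\alpha\Delta.$$
The self-adjoint operator $D+D^2/4$ kills constants and has norm at most $5/4$. Its quadratic form at $f(v)=\mathbf 1_Z(v)/\pi_v$ equals $\sum_{u,v\in Z}K(u,v)$. Therefore
$$\begin{aligned}
\sum_{u,v\in Z}K(u,v)&\le\frac54\|f-n\|^2_{L^2(\pi)}
=\frac{5n}4\Big(\sum_{v\in Z}\frac{(1-x_v)^2}{x_v}+\sum_{v\notin Z}x_v\Big)\\
&\le\frac{5n}4\big(J_2+J_1+2|V\setminus Z|\big)\le C_\varepsilon n^{1+\alpha}\Delta.
\end{aligned}$$
For the diagonal terms, (5) and $1-1/x\le x-1$ give
$$-\sum_{v\in Z}K(v,v)\le\sum_{v\in Z}(x_v-1)=\sum_{v\notin Z}(1-x_v)\le|V\setminus Z|.$$
Adding the last two bounds shows that $2\sum_AK_A\le C_\varepsilon n^{1+\alpha}\Delta$. Since $0\le\kappa\le Cn^{-2+4\alpha}\log n$,
$$I_1\le C_\varepsilon n^{-1+5\alpha}(\log n)\,\Delta.$$

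**The term $I_2$.** By Cauchy–Schwarz and (25),
$$I_2\le Cn^{2\alpha}(\log n)\,\bar K\bar\delta\le Cn^{-1/2+6\alpha}(\log n)\,\Delta.$$

**The term $I_3$.** The set $U_j$ contains $j-r$ states outside $Z$, and each has $\chi_w^2\ge\eta n/4$. By Lemma 7,
$$\frac{j-r}j\le\min\{1,\ C_\varepsilon n^{\alpha-1}\Gamma\}\le C_\varepsilon n^{(\alpha-1)/2}\sqrt\Gamma.$$
Exactly $s-1$ pairs have $r(A)=s$, so $\sum_Ar(A)^{-2}\le H_N$ for every order of visits. By Cauchy–Schwarz and (20),
$$\mathbb E\sum_A\frac{|K_A|\sqrt\Gamma}{r^2}\le\Big(\sum_AK_A^2\,\mathbb E\,r^{-2}\Big)^{1/2}\big(H_N\,\mathbb E\Gamma\big)^{1/2}\le Cn^{\alpha/2}\bar K\sqrt{\Delta\log n}.$$
With (25), this gives
$$I_3\le C_\varepsilon n^{-1/2+5\alpha}(\log n)\,\Delta.$$

**Conclusion.** Since $\alpha=1/100$, the three bounds give
$$\mathbb E\Lambda_Z\le C_\varepsilon n^{-2/5}\Delta\le\Delta/8$$
for large $n$. By (18),
$$\mathbb E\tau+1-nH_n\ge\Delta/8\ge0.$$
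Every largeness condition on $n$ depended only on the absolute constant $\varepsilon$. This proves the inequality in (1).

Suppose equality holds. The two cases disposed of earlier gave strict inequality, so we are in the present case and $\Delta=0$.

Then $J=0$, so there are no heavy states and $M$ is empty. Hence $S=W=V$ and $\pi$ is uniform. By (24), $\chi\equiv0$. By (4), every $q_v$ vanishes, so $\operatorname{tr}D^2=0$ and $D=0$. Thus $Q(u,v)\equiv1/n$, which means that $P$ is simple random walk on $K_n$. That walk attains equality. ∎
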